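# One cannot hear whether a group is free

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a Cayley graph of a free group whose return probabilities are exactly those of continuum many pairwise non-quasi-isometric groups. Every countable torsion-free group embeds in a group with these return probabilities. This disproves the conjecture that a group with algebraic cogrowth series is virtually free. It also answers a question of Dudko and Grigorchuk in a strong negative form.

## 1. Introduction

A *marked group* is a group $G$ with a finite generating set $S$ such that $S\cap S^{-1}=\emptyset$. Put $M=\sum_{s\in S}(s+s^{-1})$, and let $\tau$ extract the coefficient of the identity. The *cogrowth number* $\mu_k(G)=\tau(M^k)$ counts the words of length $k$ that are trivial in $G$. These numbers carry the same information as the return probabilities of simple random walk, or its Kesten spectral measure. We call marked groups *isospectral* if their cogrowth numbers agree.

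**Previous results.** Kesten [K] showed that the spectral measure detects amenability, and detects whether $S$ is a free basis. Valette [V] asked whether one can hear the shape of a group. Dudko and Grigorchuk [DG], and Grigorchuk, Nagnibeda and Pérez [GNP], found continuum many non-quasi-isometric groups with the same spectrum *as a set*.

Question 1 of [DG] asks whether the spectral *measure* determines the Cayley graph. Some coincidences follow from earlier work. The measure of an $\tilde A_2$-group depends only on the order of its building [CM], and buildings of the same order need not be quasi-isometric [KL]. This gives finite isospectral families.

Virtually free groups have algebraic cogrowth series $\sum\mu_kx^k$ for every generating set, by [MuS] and the Chomsky–Schützenberger theorem. The converse is stated as an open problem in [Bo] and as a conjecture in [Bi, AER].

**New results.**

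**Theorem 1.** *For every $d$ there is a marked group $B$, whose underlying group is free, with the following property. For every torsion-free $d$-generated group $\Gamma$ there is a finitely generated torsion-free group $H$ such that $\Gamma*H$, suitably marked, is isospectral to $B$.*

**Corollary 2.** *There is one isospectrality class, with algebraic cogrowth series, that contains:*

1. *a free group;*
2. *for each countable torsion-free group, a group containing it;*
3. *continuum many pairwise non-quasi-isometric groups.*

Thus algebraic cogrowth does not imply virtual freeness. The spectral measure also fails to detect hyperbolicity, finite presentability, residual finiteness, the Haagerup property and solvability of the word problem.

By Kesten's theorem, the marking of $B$ cannot be a free basis. Our construction uses infinitely many relators, so it leaves the conjecture open for finitely presented groups.

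**Method.** We add relators one length at a time, in exactly the number needed to match $B$. The difficulty is to show that this number is always positive and never too large, since the consequences of shorter relators far outnumber the new ones. We choose relators in families invariant under the automorphisms of a regular tree. Their main interactions can then be absorbed into one change of variable, and the remainder is bounded coefficient by coefficient. The tools are Nielsen cancellation and Speicher's free cumulants.

Throughout, $m$ is a sufficiently large even integer. Constants $C$ and implied constants depend only on $d$.

## 2. Cumulants and majorants

### Free cumulants

For a sequence $\omega=(g_1,\dots,g_k)$ in a group, the free cumulant $\kappa(\omega)$ is defined recursively by
$$\tau(g_1\cdots g_k)=\sum_{I\ni1}\kappa(\omega|_I)\prod_{\text{gaps}}\tau(\text{gap}).\tag{1}$$
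Here $I\subset\{1,\dots,k\}$, and the gaps are the maximal intervals outside $I$. So $\kappa(\omega)$ depends only on which subwords are trivial. It vanishes unless $\omega$ is trivial, and it equals $1$ if $\omega$ is its only nonempty trivial subword. We extend $\kappa$ multilinearly and use the following standard facts [NS, Lectures 11 and 15; MS, Chapter 9].

* **(F1)** On group elements, $\kappa$ is cyclically invariant and $|\kappa|\le16^k$. It vanishes if $k\ge2$ and some entry is $1$.
* **(F2)** Mixed cumulants of different free factors vanish. The same holds for operator-valued cumulants in amalgamated products. A cumulant of free generators and their inverses vanishes unless it has even length and alternates between $s$ and $s^{-1}$ for a single $s$.
* **(F3)** (Krawczyk–Speicher.) Suppose each entry is a product of letters. Then $\kappa$ is the sum, over those noncrossing partitions of the letters that connect all the entries, of the products of the cumulants of the blocks.
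* **(F4)** Let $\mathbb E$ be a conditional expectation, let $A$ lie in its range, and put $f=\mathbb E(\zeta-A-Y)^{-1}$. Then, formally in $1/\zeta$,
$$f^{-1}=\zeta-A-\sum_{k\ge1}\kappa_k^{\mathbb E}(Yf,\dots,Yf,Y).$$

Put $\mathcal K_G(g)=\sum_k\kappa_k(M,\dots,M)g^k$. For $g=\tau((\zeta-M)^{-1})$ we have $\zeta g=1+\mathcal K_G(g)$. Define the *defect*
$$D_G=\mathcal K_G-|S|\,\mathcal K_{\mathbb Z},\qquad \mathcal K_{\mathbb Z}(g)=\sqrt{1+4g^2}-1.$$
It is additive under free products and is zero for a free basis. Call $G$ *even* if all its relations have even length. Then $D_G$ is a series in $t=g^2$ divisible by $t^2$.

Adding free factors $\mathbb Z$ lets us equalize $|S|$ without changing defects. After this is done, equal defects mean isospectrality. If the defects of two even groups agree below $t^n$, the difference of their coefficients of $t^n$ equals the difference of their numbers $\mu_{2n}$.

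**Lemma 3.** *If the defects of two even torsion-free marked groups agree below $t^n$, their coefficients of $t^n$ are congruent modulo $4n$.*

*Proof.* Equalize $|S|$. Let $p_k$ count the trivial words of length $k$ that are not proper powers of words. Torsion-freeness gives $\mu_k=\sum_{l\mid k}p_l$, so the difference in question is the difference of the numbers $p_{2n}$. Freely trivial words contribute equally for both groups. On the remaining words, rotation and inversion act with orbits of size $4n$, because no nontrivial element of a free group is conjugate to its inverse. ∎

### Majorants

Write $h_i$ for the coefficient of $v^i$ in $h$, write $|h|=\sum|h_i|v^i$, and write $\ll$ for coefficientwise inequality. Call $E=1+U$ *admissible* if
$$U=s(1+U)^2,\qquad s=mv\Big(1+\sum_{i\ge1}\vartheta_iU_iv^i\Big),\qquad \vartheta_i\in[\tfrac12,\tfrac32].$$
Every sequence $(\vartheta_i)$ determines such an $E$. We have $E=\sum_k\mathrm{Cat}_ks^k$ and $E^2=\sum_k\mathrm{Cat}_{k+1}s^k$, where $\mathrm{Cat}_k$ are the Catalan numbers. Also $\frac m2vE\ll U\ll\frac{3m}2vE^3$. Hence
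$$E^2\ll4E,\qquad \tfrac m2E_i\le E_{i+1}\le24mE_i.\tag{2}$$
Given an admissible $E$, put $\|h\|=\sup_{i\ge0}|h_i|/E_i$, ignoring any negative powers. For power series $h,h'$, (2) gives
$$\|hh'\|\le4\|h\|\|h'\|,\qquad \|v^ph\|\le(2/m)^p\|h\|,\qquad \|v^{-p}h\|\le(24m)^p\|h\|.\tag{3}$$
For series, $O(\varepsilon)$ means norm at most $C\varepsilon$. All estimates are uniform in $E$.

## 3. The free group

For $k=2,3,4$, let $H_k=\langle r_1,\dots,r_k\mid r_1\cdots r_k\rangle$, which is free of rank $k-1$. Let $B$ be the free product of $\langle a\rangle$ with $l_k$ copies of each $H_k$, where
$$(l_2,l_3,l_4)=(3m/2,\;m^2,\;m^3/4).$$
Mark $B$ by $a$ and all elements $ra$, where $r$ runs through the displayed generators of all the copies. This marking is even.

**Lemma 4.** *There is a series $U=mt+\cdots$ such that*
$$U=mt\big((1+U)^3+\varepsilon_1\big),\qquad D_B=2t\big((1+U)^6-1+\varepsilon_2\big).$$
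*Here $\varepsilon_1,\varepsilon_2$ are power series in $mt$ and $U$ without constant term. They become $O(1/m)$ when $mt$ and $U$ are replaced by series of norm $O(1)$ without constant term.*

*Proof.* We have $M=Xa+(Xa)^*$ with $X=1+\sum r$. The element $Xa$ is R-diagonal. Its alternating cumulants equal the even cumulants of
$$\hat X=\begin{pmatrix}0&X\\X^*&0\end{pmatrix},$$
since both sequences determine the cumulants of $XX^*$ by the same formula [NS, Lectures 11 and 15]. Thus $\mathcal K_B=2\mathcal K_{\hat X}$.

Write $(\mathrm{id}\otimes\tau)(\zeta-\hat X)^{-1}=\begin{pmatrix}g&\xi\\ \xi&g\end{pmatrix}$ and apply (F4). The trace and the off-diagonal entry give
$$\mathcal K_B=\Phi:=\sum_{n\ge1}\ \sum_{\epsilon\in\{+,-\}^n}\kappa(X^{\epsilon_1},\dots,X^{\epsilon_n})\,t^i\xi^j,\qquad \xi=(t-\xi^2)\Psi.$$
Here $X^+=X$ and $X^-=X^*$, the cyclic pattern $\epsilon$ has $2i$ sign changes, and $j=n-2i$. The series $\xi\Psi$ is the part of $\Phi$ with $\epsilon_1=\epsilon_n=+$.

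The summand $1$ of $X$ contributes $2\xi$ to $\Phi$, and by (F2) each copy of $H_k$ contributes separately. The Cayley graph of $H_k$ is a tree of directed $k$-cycles. So a trivial word is freely trivial if its signs alternate, or if it has fewer than $k$ letters of each sign. In particular, the terms with $j=0$ sum to $k\mathcal K_{\mathbb Z}$.

Now suppose $j\ge1$ and $i+j\le k$. If the signs are balanced, each occurs $i+j/2<k$ times, so the term is zero, as it is for free generators. Otherwise the imbalance is at most $j$ and must be a multiple of $k$. Only the two constant patterns of length $k$ remain, and each contributes $k\xi^k$.

Put $U=m\xi$. Since $1+\sum_kkl_k\xi^{k-1}=(1+U)^3$, we get
$$\Psi=(1+U)^3+\varepsilon,\qquad D_B=2\xi\big((1+U)^3+\varepsilon'\big)-\mathcal K_{\mathbb Z}.$$
Each of $\varepsilon,\varepsilon'$ has the form $\sum_kl_k\psi_k(t,\xi)$, where $\psi_k$ starts in total degree at least $k$ and has coefficients bounded by $C^{\text{degree}}$. Since $l_k=O(m^{k-1})$, these errors are $O(1/m)$ whenever $t,\xi=O(1/m)$. Finally, use $\xi=t\Psi/(1+\xi\Psi)$ and $\mathcal K_{\mathbb Z}=2t-2t^2+\cdots$. ∎

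## 4. A group with adjustable cogrowth

Put
$$q=m^{400}+1,\qquad N=m^{2001},\qquad n_0=10^4.$$
Let $F$ be free of rank $(q+1)/2$, with identity $o$ and Cayley tree $T$. Vertices of $T$ are called *sites*.

A *type* is an integer $\theta\in[1,2qN]$. A *label* consists of a type, a residue modulo $100$, a bit, and one of three *roles*. Let $\Lambda$ be the free product of $F$ with the free group on the labels. For a label $a$ and a site $s$, put $a_s=sas^{-1}$. These *$a$-letters* freely generate a group $L$, and $\Lambda=L\rtimes F$. The *steps* of a word in $a$-letters are the geodesics of $T$ joining consecutive sites.

A *cell* $c$ is specified by a type $\theta$, an integer $r=4R+3+\iota\ge603$ with $0\le\iota\le3$, and three sites $x,y,z$, not necessarily distinct. We call $x$ its *centre*. The cell is the positive word of $r$ $a$-letters with site sequence
$$x,\ (y,x,z,x)^R,\ y,\ x^{1+\iota},$$
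where exponents denote repetition. Each label records $\theta$, the residue of $r$, and which of the symbols $x,y,z$ the letter stands for. Its bit is $1$ exactly at the $\lfloor r/100\rfloor$-th letter from either end. Any eight consecutive letters include all three roles.

Put $J=d(x,y)+d(x,z)$. The total length of the steps of $c$ is
$$h(c)=2RJ+2d(x,y),\qquad 0.4\,rJ\le h(c)\le rJ.\tag{4}$$
The *weight* of $c$ is $n(c)=r+h(c)+1$. A cell centred at $o$ has length $n(c)-1$ in $\Lambda$.

**Lemma 5.** *Consider cells of one type and one centre. Two distinct cells have a common prefix or suffix of at most $r/100$ letters, where $r$ refers to either cell. A reduced product of at least two cells or their inverses is strictly longer than each factor in $L$. If the centre is $o$, the same holds in $\Lambda$.*

*Proof.* If the values of $r$ differ, the residue or the bit distinguishes the cells early enough. If they agree, the sites differ within seven letters of either end. In $\Lambda$, a cancellation therefore removes at most $(r/100)(1+J)<(r+h(c))/2$ letters from $c$. So in both groups each cancellation removes less than half of each adjacent factor. ∎

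A *family* consists of all cells with given $\theta$, $r$, $d(x,y)$ and $d(x,z)$. Its *size*, the number of its members centred at $o$, lies in $[q^J,2q^J]$ and equals $1$ if $J=0$.

**Lemma 6.** *Let $n\ge n_0$, and let $\nu$ be an integer with $2N\le\nu\le m^{1.1n}$. There is a collection of families of weight $n$ and total size $\nu$ in which each type has total size at most $2\nu/N$.*

*Proof.* Let $J_*$ be maximal with $2q^{J_*}\le\nu/N$. For $J\le J_*$ we have $J\le1.1n/400$, so $n-4\ge150(2J+4)$. Write
$$n-4=R(2J+4)+2j+\iota,\qquad R\ge150,\quad 0\le j\le J,\quad 0\le\iota\le3.$$
Taking $d(x,y)=j$ and $d(x,z)=J-j$ defines a family of weight $n$ for every type. Let $s_J$ be its size. Greedy expansion gives $\nu=\sum_{J\le J_*}\delta_Js_J$ with $0\le\delta_J\le2qN$. Use the $J$-th family for the types $\theta\le\delta_J$. ∎

Given such integers $\nu_n$ for $n$ in an interval beginning at $n_0$ (possibly empty or infinite), select families by Lemma 6. From now on, cells belong to the selected families. Let $\Delta_{\theta,x}\le L$ be generated by the cells of type $\theta$ and centre $x$. Define
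$$K=\langle\Lambda,\ b_\theta\ (1\le\theta\le2qN)\mid[b_\theta,\Delta_{\theta,o}]=1\rangle,$$
marked by the basis of $\Lambda$ and the $b_\theta$. This marking is even. The kernel of the retraction $K\to\Lambda$ is free on conjugates of the $b_\theta$ indexed by $\Lambda/\Delta_{\theta,o}$. Hence $K$ is torsion-free.

**Lemma 7.** *Adding the families of weight $n$ to those of smaller weight leaves $\mu_k(K)$ unchanged for $k<2n$, and increases $\mu_{2n}(K)$ by $4n\nu_n$.*

*Proof.* By the description of the kernel, a newly trivial word has trivial image in $\Lambda$ and contains two letters $b_\theta^{\pm1}$ whose positions in $\Lambda$ differ by a new element of $\Delta_{\theta,o}$. By Lemma 5, both cyclic arcs between these letters have length at least $n-1$. So the word has length at least $2n$. Equality holds exactly for the $4n$ rotations of $b_\theta cb_\theta^{-1}c^{-1}$ and its inverse, for each new cell $c$ centred at $o$. ∎

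In Sections 5 and 6, finitely many families are selected. Put $e_i=4(i+1)\nu_{i+1}$, with $e_i=0$ for unused weights. We assume that
$$e_i\le2^{12}E_i\quad\text{for all }i,\tag{5}$$
where $E$ is the admissible series defining the norm.

## 5. Counting words with nonzero cumulant

Write $K=W\rtimes F$, where $W$ is generated by $L$ and the *$b$-letters* $b_{\theta,x}=xb_\theta x^{-1}$, subject to $[b_{\theta,x},\Delta_{\theta,x}]=1$. Every automorphism of $T$ acts on $W$ by moving sites.

For a word $\omega$ of $k$ letters or their inverses, with sites $s_1,\dots,s_k$, put
$$\operatorname{tour}(\omega)=\sum_{i\in\mathbb Z/k}d(s_i,s_{i+1}),\qquad \ell(\omega)=\tfrac12\big(k+\operatorname{tour}(\omega)\big).$$
Let $\Omega$ consist of the words with $\kappa(\omega)\ne0$ that involve more than one generator of $W$. We count these up to translation by $F$, normalizing $s_1=o$ when needed.

A *relator word* is a rotation of $b_{\theta,x}cb_{\theta,x}^{-1}c^{-1}$ or its inverse, where the cell $c$ has type $\theta$ and centre $x$. It has $k=2r+2$ and $\ell=n(c)$. It has no proper nonempty trivial subword, so $\kappa=1$.

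**Proposition 8.** *For any fixed constant $C_0$,*
$$\sum_{\omega\in\Omega}C_0^k\,\ell(\omega)\,v^{\ell(\omega)-1}=O(1).$$
*If the relator words with $r\le4000$ are omitted, the sum is $O(1/m)$. For each $k$, the set $\Omega$ contains finitely many words with $k$ letters.*

*Proof.* **Step 1: a planar diagram.** Consider a sequence $\omega$ of $b$-letters, their inverses, and elements of $L$. Suppose it begins with $b^{\pm1}$, where $b=b_{\theta,x}$. The group $W$ is an amalgam over $\Delta=\Delta_{\theta,x}$ with $\Delta\times\langle b\rangle$ as one factor. The operator-valued version of (1), with (F2), gives
$$\tau(\omega)=\sum_V\kappa(\omega|_V)\sum_{\substack{c_1,\dots,c_p\in\Delta\\c_1\cdots c_p=1}}\ \prod_{i=1}^p\tau(\omega_ic_i^{-1}).$$
Here $V$ ranges over sets of positions carrying $b^{\pm1}$ and containing the first position, $p=|V|$, and $\omega_i$ is the gap following the $i$-th element of $V$.

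Expand each $\tau(\omega_ic_i^{-1})$ by (1), using $c_i^{-1}$ as the distinguished entry. The result has the form (1) for $\omega$. Since (1) determines the cumulants,
$$\kappa(\omega)=\sum_V\kappa(\omega|_V)\sum_{c_1\cdots c_p=1}\ \prod_{i=1}^p\kappa(\omega_i,c_i^{-1}).\tag{6}$$

Now write $\omega\in\Omega$ around a disc. By (F2) it contains a $b$-letter. Rotate if necessary, choose a nonzero term in (6), and draw the polygon with vertices $V$. If $c_i=1$, then $\omega_i$ is empty by (F1). Each other side is called a *chord* and carries the reduced word $c_i$.

Repeat this with each sequence $(\omega_i,c_i^{-1})$ until no $b$-letters remain. Every polygon has a chord, since none of these sequences consists of one $b$-letter and its inverse alone. The chords cut the disc into regions whose adjacency graph is a tree.

In each polygon, choose a noncrossing cancellation pairing for $c_1\cdots c_p$. In each other region, choose a partition giving a nonzero term in (F3). Every block has at least two letters. It has at most one letter on any chord, because chord words are reduced, while consecutive letters of a block are mutually inverse and enclose a freely trivial word.

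Merge blocks that share a chord letter into *classes*. A class, viewed as a graph of blocks, maps locally injectively to the tree of regions, and hence injectively. So it meets each chord at most once. If it meets a chord, it contains letters of $\omega$ on both sides of that chord. All letters of a class have the same label and site.

The classes induce a noncrossing partition $\pi$ of the $a$-letters of $\omega$. The polygons give a noncrossing partition $\beta$ of the $b$-letters. Let $\mathcal T$ be the bipartite tree formed by the blocks of $\pi$ and the faces between them. A chord crosses exactly the classes separating its endpoints. So its letters correspond, in order, to the classes on the path in $\mathcal T$ between the faces containing its endpoints.

By the connectivity in (F3), every class meets a chord. Moreover, the chords can be ordered so that each one after the first either

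* shares a class with an earlier chord, or
* shares an end face with an earlier chord of the same polygon.

Fix such an order, depending only on $(\pi,\beta)$.

**Step 2: the length of the tour.** Process the chords in order. A class is *old* if it meets an earlier chord, and *new* otherwise. The earlier paths form a subtree of $\mathcal T$, so the old letters of the current chord form an interval. The new letters form at most two *branches* leading away from this subtree. If there are no old letters, the whole chord is one branch.

Let a branch have classes $Q_1,\dots,Q_l$, with sites $u_1,\dots,u_l$. All old letters of $\omega$ lie in one gap of $Q_1$. The complementary cyclic interval begins and ends in $Q_1$, and visits $Q_1,\dots,Q_l,\dots,Q_1$ in that order. Let $u_-,u_+$ be the sites of the nearest old letters before and after this interval. Adding the branch increases the tour through the old letters by at least
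$$2d(u_1,[u_-,u_+])+2\sum_{i<l}d(u_i,u_{i+1}).$$
For the first chord, omit the first term. The increases for two branches add, because old letters separate their intervals on both sides.

If an old letter at site $u_0$ precedes the branch on the chord, then $d(u_1,[u_-,u_+])$ is at least the length of the part of $[u_0,u_1]$ outside $\operatorname{hull}(u_0,u_-,u_+)$. Thus each chord contributes to $\frac12\operatorname{tour}(\omega)$ at least the total length of its steps, less two losses:

* (a) the steps between old letters;
* (b) for each step leaving the old interval, its part inside the corresponding hull.

**Step 3: charging the losses to cells.** Write each chord as a reduced product of cells and their inverses. Its path in $T$ is the concatenation of their paths, with a *stub* removed from both cells at each junction. The two stubs at a junction trace the same path. By Lemma 5, a stub meets at most $r/100$ steps of either cell.

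Call a cell *determined* if at least eight of its uncancelled letters are old. Its three sites can then be read from old letters. Call the other cells *active*. An active cell has at least $r/2$ new letters.

Within a chord, process the determined cells first. Then process the active cells, working outward from the old interval, or from the starting face if there are no old letters. Let $c_0$ be the first cell of the first chord.

For each active $c\ne c_0$, let $\mathcal H_c\subset T$ be the hull of these previously known sites:

* the sites $u_\pm$ of its chord, if there are any;
* the sites of old letters in or adjacent to its uncancelled part;
* the three sites of each neighbouring cell already processed;
* its centre, if it begins a chord with no old letters (the centre is then known from the polygon).

There are at most twenty such sites, and they include a site of $c$. Put
$$p(c)=\operatorname{length}([x,y]\cap\mathcal H_c)+\operatorname{length}([x,z]\cap\mathcal H_c)\le J.$$
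The losses (a) and (b) within $c$ lie in $\mathcal H_c$ and affect at most eight steps. They total at most $8p(c)$.

At a junction involving an active cell, charge both stubs to the cell processed later. That cell $c$ is active, and the stubs lie in $\mathcal H_c$. So $c$ is charged at most $4(r/100)p(c)$ for stubs. Since $8+4r/100\le\lfloor r/10\rfloor$, discarding the contributions of determined cells gives
$$\tfrac12\operatorname{tour}(\omega)\ge h(c_0)+\sum_{c\ne c_0\text{ active}}\big(h(c)-\lfloor r/10\rfloor p(c)\big).\tag{7}$$
By (4), each summand is at least $0.3\,rJ$.

**Step 4: summation.** For a given $k$, fix the following data:

* the partitions $\pi$ and $\beta$;
* the signs of all letters, and their labels apart from the type;
* the number of new letters in each cell that has any;
* for each active cell, its value of $r$, its orientation, and the positions of its cancelled and old letters.

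There are at most $C^k$ choices. Indeed, a cell with $l\ge1$ new letters requires at most $C^l$ choices, and each class is new only once.

Given these data, $\omega$ is determined by $c_0$ and the sites of the other active cells. Types are inherited from old letters or polygons. Determined cells copy their sites from old letters. Each $b$-letter is determined by a chord of its polygon. This also proves the finiteness assertion.

Fix all choices made before an active cell $c\ne c_0$. Its type, its value of $r$ and one of its sites are known. We construct its two geodesics $[x,y]$ and $[x,z]$ successively, each from a known endpoint. Since $\mathcal H_c$ has at most twenty leaves, a geodesic from a given point has boundedly many ways to run a prescribed distance inside $\mathcal H_c$. Each family therefore offers at most $C(p+1)q^{J-p}$ choices with $p(c)=p$. These choices are accounted for by the series
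$$Z_{\theta,r}=C\sum_{\substack{\text{families with}\\ \text{these }\theta,r}}\ \sum_{p=0}^J(p+1)q^{J-p}(1+h)\,v^{h-\lfloor r/10\rfloor p}.$$

We claim that $\|Z_{\theta,r}\|\le C$. If $r\le2000$, then Lemma 6, (3) and (5) give
$$\|Z_{\theta,r}\|\le\frac{C(24m)^{2000}}N\sum_{p\ge0}(p+1)\Big(\frac{(24m)^{200}}q\Big)^p\le C.$$
If $r>2000$, we sum over all possible families, of which there are $J+1$ for each $J$:
$$\|Z_{\theta,r}\|\le C\sum_{J\ge0}(J+1)^3(1+rJ)\,q^J(2/m)^{0.3rJ}\le C.$$

Let $X_r=\sum n(c)v^{n(c)-1}$, summed over the cells with $r$ letters centred at $o$. If $e\ge0$ is the excess in (7), then
$$\ell(\omega)\le k(1+e)\prod_{c\text{ active}}(1+h(c)).$$
Majorize $(1+e)v^e$ by $(1-v)^{-2}$, and sum over the active cells in reverse order. The sum of $\ell(\omega) v^{\ell(\omega)-1}$ over words with $k$ letters whose cell $c_0$ has $r$ letters is then
$$\ll C^k\,v^{(k-2r-2)/2}X_rE.\tag{8}$$

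Here $k$ is even, because the relations of $W$ have even length. The first chord has at least $r$ letters by Lemma 5, and each of its classes contains at least two letters of $\omega$. So $k\ge2r+2$, with equality only for relator words.

Finally, $\|X_r\|\le C$ by (5). For $r>4000$, summing over all types and all possible families gives $\|X_r\|\le Cr\,m^{2401}(2/m)^r$. Multiply (8) by $C_0^k$ and sum, using (3). The terms with $r>4000$ or $k>2r+2$ total $O(1/m)$, and the rest total $O(1)$. ∎

## 6. The defect of $K$

**Proposition 9.** *There is a change of variable $t=v+\cdots$ such that*
$$t/v=1+O(1/m),\qquad D_K/v=\sum_ie_iv^i+O(1/m).$$

*Proof.* Let $A_j\in\mathbb C[F]$ be the sum over the sphere $S_j$ of radius $j$. It is a polynomial in $A=A_1$, by the relations $A^2=A_2+q+1$ and $AA_j=A_{j+1}+qA_{j-1}$ for $j\ge2$. Write $M=A+Y$. Let $\mathbb E$ restrict coefficients from $K$ to $F$, and put $f=\mathbb E(\zeta-M)^{-1}$ and $g=f(o)$.

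For $y_i\in W$ and $h_i\in F$,
$$\kappa^{\mathbb E}(y_1h_1,\dots,y_kh_k)=\kappa\big(y_1,\ h_1y_2h_1^{-1},\ (h_1h_2)y_3(h_1h_2)^{-1},\ \dots\big)\,h_1\cdots h_k,$$
because the right side satisfies the defining moment–cumulant relations. So (F4) gives $f=(\zeta-A-\sigma)^{-1}$, where
$$\sigma=\sum_{\omega:\,s_1=o}\kappa(\omega)\prod_{i<k}f(s_i^{-1}s_{i+1})\cdot s_k.$$
Cumulants in $W$ are invariant under $\operatorname{Aut}T$. Induction on the order in $1/\zeta$ therefore shows that $f$ and $\sigma$ are radial. Words involving only one generator contribute the scalar $\mathcal K_{\mathbb Z}(g)/g$ for each label and each $b_\theta$. Write the contribution of $\Omega$ as $\sum_j\sigma_jA_j$.

**The change of variable.** The series $f(s)$ is divisible by $\zeta^{-|s|-1}$. So a word with $k$ letters contributes to $\sigma_j$ in order at least $j+k-1$. There are finitely many such words for each $k$. We may therefore substitute a scalar series $\lambda=\zeta+\cdots$ for $A$ in $\sigma$ and solve $\lambda+\sigma(\lambda)=\zeta$ formally. Define $w=\zeta^{-1}+\cdots$, $v$ and $\hat f$ by
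$$\lambda=w^{-1}+qw,\qquad v=w^2,\qquad f(s)=w^{|s|+1}\hat f(s).$$
Put
$$P_j=|S_j|\,\sigma_jw^{j+1}=\sum_{\omega\in\Omega,\ |s_k|=j}\kappa(\omega)\,v^{\ell(\omega)}\prod_{i<k}\hat f(s_i^{-1}s_{i+1}).\tag{9}$$

Let $V_j=(qw)^j\sum_{l=0}^j(qv)^{-l}$, with $V_j=0$ for $j<0$. The recurrence for the spheres gives
$$A_j(\lambda)=V_j-V_{j-2},\qquad \frac{A_j(\lambda)-A_j}{\lambda-A}=\sum_{i<j}V_{j-1-i}A_i,\qquad (\lambda-A)^{-1}(s)=\frac{w^{|s|+1}}{1-v}.$$
Hence $\zeta-A-\sigma=(\lambda-A)(1+\sum_i\eta_iA_i)$, where
$$\eta_i(qw)^i=\sum_{j>i}\frac{P_j}{(q+1)v}\sum_{l=0}^{j-1-i}(qv)^{-l}.\tag{10}$$
It follows that
$$\hat f(s)=\frac1{1-v}-\sum_i\eta_i\sum_{d(s,s')=i}w^{|s'|-|s|}\hat f(s').\tag{11}$$

**Bounding $\hat f$.** In (9) we have $\ell(\omega)\ge j+k/2\ge j+2$, while (10) and (11) together divide $P_j$ by at most $v^j$. So these equations determine $\hat f$ order by order. It is the coefficientwise limit of the iteration starting at $\hat f=1$, and it is a series in $v$.

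Suppose an iterate satisfies $\sup_s\|\hat f(s)\|\le2$. Then Proposition 8, (F1) and (10) give
$$\sum_j(j+1)|P_j|/v=O(1),\qquad \sum_i|\eta_i(qw)^i|=O(1/q).\tag{12}$$
In (11), at most $2q^{i-l}$ points $s'$ have $|s'|-|s|=i-2l$. By (3), the next iterate is therefore $1+O(1/m)$, uniformly in $s$. So the limit satisfies $\hat f(s)=1+O(1/m)$, and (12) holds for it.

At $s=o$, equations (10)–(12) give
$$g=\frac w{1-v}-w\delta,\qquad q\delta=\sum_jjP_j/v+O(1/m).\tag{13}$$
In particular, $t/v=(g/w)^2=1+O(1/m)$, with constant term $1$.

**Computing the defect.** Define $u=g+\cdots$ by $g=u/(1-u^2)$. Then $\mathcal K_{\mathbb Z}(g)=2gu$ and $1+(q+1)gu=g(u^{-1}+qu)$. Since $D_K=\zeta g-1-|S|\mathcal K_{\mathbb Z}$, we obtain
$$D_K=g(w-u)\Big(q-\frac1{uw}\Big)+g\sum_j\sigma_jA_j(\lambda).\tag{14}$$
We have $u/w=1+O(1/m)$, and (13) gives
$$w-u=w\delta\,\frac{(1-w^2)(1-u^2)}{1+uw}=w\delta\,(1+O(1/m)).$$
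Also $\delta/v=O(m/q)$. So the first term of (14), divided by $v$, is $\sum_jjP_j/v+O(1/m)$. By (12) and the formula for $A_j(\lambda)$, the second term divided by $v$ is $\sum_jP_j/v+O(1/m)$. Thus
$$D_K/v=\sum_j(j+1)P_j/v+O(1/m).$$

By Proposition 8, up to an error $O(1/m)$ we may keep only relator words in (9) and replace $\hat f$ by $1$. A cell of weight $n$ gives two cyclic relator words. Summing $j+1$ over the rotations of either one gives $k+\operatorname{tour}=2n$. The result is $\sum_n4n\nu_nv^{n-1}=\sum_ie_iv^i$. ∎

## 7. Proof of the main results

Let $\gamma_1,\dots,\gamma_{d'}$, with $d'\le d$, be distinct nontrivial generators of $\Gamma$. Mark $\Gamma'=\Gamma*\langle a\rangle$ by $a,\gamma_1a,\dots,\gamma_{d'}a$. This marking is even.

For $2\le n<n_0$, let $R_n=\langle x_1,\dots,x_{2n}\mid x_1\cdots x_{2n}\rangle$. It is an even marked free group with defect $4nt^n+\cdots$. By (F1), the coefficient of $t^l$ in the defect of $\Gamma'$, or of any of these $R_n$, is at most $C^l$ in absolute value.

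Given $\nu_2,\dots,\nu_n$, let $G_n$ be the free product of

* $\Gamma'$;
* $\nu_i$ copies of $R_i$, for $2\le i\le\min(n,n_0-1)$;
* the group $K$ built from the $\nu_i$ with $n_0\le i\le n$.

Now put $e_i=4(i+1)\nu_{i+1}$ for all $1\le i<n$. We choose the positive integers $\nu_n$ inductively so that the following holds.

> **(H$_n$)** $D_{G_n}\equiv D_B\pmod{t^{n+1}}$, and some admissible $E$ satisfies $E_i\le e_i\le2^{12}E_i$ for $1\le i<n$.

By (2), these inequalities imply $2N\le\nu_i\le m^{1.1i}$ for $i\ge n_0$. So $K$ is defined and satisfies (5). The statement (H$_1$) holds for any admissible $E$.

Assume (H$_n$). Use the norm given by $E$ and the variable $v$ given by Proposition 9. Adding the defects of the free factors gives
$$D_{G_n}/v=\sum_{1\le i<n}e_iv^i+O(1/m).$$
Define $e_n$ to be the coefficient of $t^{n+1}$ in $D_B-D_{G_n}$. Then
$$D_B/v\equiv\sum_{i=1}^ne_iv^i+O(1/m)\pmod{v^{n+1}}.\tag{15}$$

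Express the series $U$ of Lemma 4 in the variable $v$.

**Claim.** For $1\le i\le n$, the series $1+U$ agrees through degree $i$ with an admissible series, and
$$U_i\le e_i\le2^{12}U_i.\tag{16}$$

We prove this by induction on $i$. The earlier cases and (H$_n$) give
$$2^{-12}E_j\le U_j\le2^{12}E_j\qquad(1\le j<i).\tag{17}$$
Put $s=U/(1+U)^2$. Modulo $v^i$ we have $\|U\|=O(1)$. Also $(1+U)^{-1}=1-s(1+U)$ has norm $O(1)$ modulo $v^i$, because $0\ll s(1+U)\ll U$ in those degrees. Since $\|mt\|=O(1)$, Lemma 4 gives
$$\frac s{mv}=\frac tv\Big(1+U+\frac{\varepsilon_1}{(1+U)^2}\Big)\equiv1+U+O(1/m)\pmod{v^i},$$
with constant term exactly $1$. By (17), its coefficient of $v^j$ lies between $\frac12U_j$ and $\frac32U_j$ for $1\le j<i$. So $1+U$ agrees with an admissible series through degree $i$.

Now (2) and (17) show that $U_i/E_i$ lies between two positive absolute constants. Lemma 4 and (15) then give
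$$e_i=\big[2(1+U)^6\big]_i+O(U_i/m).$$
By (2), the first term lies between $12U_i$ and $2^{11}U_i$. This proves (16) and the claim.

In particular, $e_n>0$. By Lemma 3, $\nu_{n+1}=e_n/(4(n+1))$ is an integer. Lemma 7, or the formula for the defect of $R_{n+1}$, gives $D_{G_{n+1}}\equiv D_B\pmod{t^{n+2}}$. The admissible series supplied by the claim completes (H$_{n+1}$). None of the constants depends on $n$ or $\Gamma$, so one choice of $m$ works throughout.

*Proof of Theorem 1.* Let $G$ be the group obtained by using all the $\nu_n$. It is finitely generated and torsion-free, and it has $\Gamma$ as a free factor. A word is trivial in $G$ exactly when it is trivial in $G_n$ for all large $n$. Hence $D_G=D_B$.

The number of generators of $G$ is bounded independently of $\Gamma$, since $\nu_i\le2^{12}(24m)^i$ for $i<n_0$. Add free factors $\mathbb Z$ to $B$ and to $G$ to bring both generating sets to one fixed size. The resulting marked groups are isospectral, and the enlarged $B$ depends only on $d$. ∎

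*Proof of Corollary 2.* Take $d=2$. The cogrowth series is algebraic because $B$ is free. Every countable torsion-free group embeds in a torsion-free 2-generated group [HNN], which gives the second assertion.

Bowditch [Bow] constructed continuum many pairwise non-quasi-isometric torsion-free 2-generated groups. Those that are not free are one-ended, by the theorems of Grushko and Stallings. Apply Theorem 1 to each of them.

By Papasoglu and Whyte [PW], the quasi-isometry type of a finitely generated torsion-free group determines the finite set of quasi-isometry types of its one-ended free factors. Each quasi-isometry class of the resulting groups $\Gamma*H$ therefore accounts for only finitely many of Bowditch's groups. So there are continuum many classes. ∎
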